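\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Metrically conical hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We give an algebraic criterion for an isolated complex hypersurface
  singularity of any dimension to be metrically conical. We then find
  all conical singularities among semi-weighted homogeneous
  hypersurfaces, Newton non-degenerate hypersurfaces, and Brieskorn
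  complete intersections.
\end{abstract}

\maketitle

\section{Introduction}

An isolated complex singularity $(X,0)\subset(\C^N,0)$ is always
homeomorphic to a cone. It is \emph{metrically conical} if, with its
inner metric, it is bi-Lipschitz equivalent to the germ at the vertex
of the metric cone on a compact space. All curves have this property,
so we take $X$ to be reduced of pure dimension $n\ge2$. We write
$X^*=X-\{0\}$.

Birbrair and Fernandes \cite{BF08} found the first non-conical complex
surfaces. With Neumann they showed that a conical weighted homogeneous
surface has its two lowest weights equal (\cite{BFN08}, see also
\cite{Fe}), and they proved a partial converse:

\begin{theorem}[\cite{BFN09}]\label{th:BFN}
  The surface $x^a+y^b+z^b=0$ is metrically conical if $a<b$.
\end{theorem}

For normal surfaces the question was then settled by the thick-thin
decomposition of Birbrair, Neumann and Pichon \cite{BNP}. Okuma
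\cite{Ok} applied this to Brieskorn complete intersection surfaces,
and Kerner and Mendes \cite{KM2} gave a criterion for normal surfaces
in terms of discriminants. In higher dimension the literature provides
obstructions, namely choking horns \cite{BFGO} and fast cycles
\cite{KM1,KM2}. For instance, by \cite{KM1} a conical semi-weighted
homogeneous complete intersection has its $n$ lowest weights equal,
provided a coordinate of lowest weight cuts out an isolated
singularity.

We will decide the question algebraically for all isolated
hypersurface singularities. Let $\gamma\colon(\C,0)\to(X,0)$ be an
\emph{arc}, that is, a non-constant holomorphic germ, and let
$q\ge\ord\gamma$ be an integer. The \emph{zoom} $\cX_{\gamma,q}$ is
the germ at $(0,0)$ of the closure of
$$\{(v,t)\in\C^N\times\C: t\ne0,\ \gamma(t)+t^qv\in X\}\,.$$
Its fibers over $t\ne0$ are smooth. We call it \emph{potentially
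  smooth} if, after some base change $t=s^e$, its normalization is a
manifold on which $s$ is a submersion.

\begin{theorem}\label{th:main}
  For an isolated hypersurface singularity $(X,0)$ the following are
  equivalent:
  \begin{enumerate}
  \item $X$ is metrically conical;
  \item the Milnor fiber of $t$ on every zoom has no rational homology
    in positive degrees;
  \item every zoom is potentially smooth.
  \end{enumerate}
  The implications $(3)\Rightarrow(1)\Rightarrow(2)$ hold for isolated
  singularities of any codimension.
\end{theorem}

Recall that $f$ is \emph{semi-weighted homogeneous} if it is the sum
of a polynomial $f_0$ of weight $1$ with an isolated singularity and
of terms of higher weight. As usual we take the weights of the
variables to be at most $\frac12$.

\begin{theorem}\label{th:swh}
  A semi-weighted homogeneous hypersurface singularity with weights
  $w_0\ge w_1\ge\dots\ge w_n$ is metrically conical if and only if
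  $$w_1=\dots=w_n\quad\text{and}\quad 1/w_0\in\Z\,.$$
\end{theorem}

Theorem \ref{th:BFN} is an instance of the case
$(\frac1a,\frac1b,\frac1b)$. Equality of the lowest weights does not
suffice, as $x^2y+y^5+z^5$ shows. For general hypersurfaces the
criterion strongly restricts the tangent cone:

\begin{theorem}\label{th:cone}
  If an isolated hypersurface singularity $\{f=0\}$ is metrically
  conical, then the lowest degree form of $f$ is a power of the
  equation of a smooth projective hypersurface. If $f$ is Newton
  non-degenerate, then $\{f=0\}$ is metrically conical if and only if
  $f$ is semi-weighted homogeneous with weights satisfying the
  conditions of Theorem \ref{th:swh}.
\end{theorem}

For surfaces with reduced tangent cone the first assertion is in
\cite{KM2}. Our last result extends Okuma's theorem to all dimensions.
Its new part is the sufficiency; for the necessity compare \cite{KM1}.

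\begin{theorem}\label{th:BCI}
  Let $X\subset\C^N$, $N>n$, be given by $N-n$ equations
  $\sum_jc_{ij}x_j^{a_j}=0$, where $a_j\ge2$ and no maximal minor of
  $(c_{ij})$ vanishes. Then $X$ is metrically conical if and only if
  the $n$ largest exponents are equal.
\end{theorem}

We do not prove $(1)\Rightarrow(3)$ in higher codimension. Our
argument rests on the fact that the normalized limits of a conical
hypersurface are complete intersections, and smoothings of these have
vanishing cycles. In general one meets the problem of smoothings with
contractible Milnor fiber, for which see \cite{FK}.

Section \ref{sec:zoom} proves
$(1)\Rightarrow(2)\Rightarrow(3)$. Sections \ref{sec:charts} and
\ref{sec:flat} prove $(3)\Rightarrow(1)$, and Section \ref{sec:appl}
deduces the other theorems. Several of the ideas have older sources.
The comparison of small balls in Lemma \ref{le:contr} is in the spirit
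of \cite{BFGO,FMS}. Lemma \ref{le:tower} is modeled on MacLane's key
polynomials \cite{Mac}, and the graded ring of Lemma \ref{le:type} is
that of Lejeune-Jalabert and Teissier \cite{LT}. Our induction on
weights resembles the one in \cite{ATW}, and patching by colors is
used in \cite{TV}. Finally, the map \eqref{eq:H} is a weighted version
of the radial map with which Theorem \ref{th:BFN} was proved.

\section{Zooms and their Milnor fibers}\label{sec:zoom}

By a \emph{degeneration} we mean a reduced germ $\cX$ of pure
dimension $n+1$ with a function $t$, such that the \emph{special
  fiber} $\{t=0\}$ is a hypersurface whose complement is a manifold on
which $t$ is a submersion. Potential smoothness is defined as for
zooms. The Milnor fiber \cite{Le} at a point of the special fiber is
the intersection of the fiber over $t$ with the closed $\eta$--ball
about the point, for $0<t\ll\eta\ll1$. We use three remarks
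repeatedly.

\smallskip\noindent(Z1) After a sufficiently divisible base change the
normalization $\cY$ of $\cX$ has reduced special fiber $Y$. Indeed,
$Y$ is then generically reduced, and a Cartier divisor in a normal
space has no embedded components. Further base changes of $\cY$ are
normal by Serre's criterion, so they do not alter $Y$. Thus $\cX$ is
potentially smooth if and only if $Y$ is smooth.

\smallskip\noindent(Z2) Let $\cW\to\cX$ be a finite map of
degenerations which preserves $t$ and is injective for $t\ne0$. After
any base change, each branch of $\cW$ has the same normalization as a
branch of $\cX$. So $\cW$ is potentially smooth if $\cX$ is.

\smallskip\noindent(Z3) The germ of $\cX_{\gamma,q}$ at any point of
the special fiber near the origin becomes a zoom after base change. To
see this, choose a curve $(v(s),s^e)$ in $\cX_{\gamma,q}$ through the
point and recenter on the arc $\gamma(s^e)+s^{eq}v(s)$. The same holds
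for the closure of $\{(v,t):t\ne0,\ tv\in X\}$ at points $(v,0)$ with
$v\ne0$.

\begin{lemma}\label{le:contr}
  If $X$ is metrically conical, of any codimension, then the Milnor
  fiber of every zoom has contractible components.
\end{lemma}
\begin{proof}
  Away from its vertex the cone is locally bi-Lipschitz equivalent to
  $\R^{2n}$, and finitely many such charts together with their images
  under homotheties cover it. So there are $c,K>0$ such that, for
  $x\in X^*$ near $0$ and $\rho\le c|x|$, the inner ball of radius
  $\rho$ about $x$ contracts within the one of radius $K\rho$.

  Put $M_\eta=\{v:|v|\le\eta,\ \gamma(t)+t^qv\in X\}$. The compact
  sets $\eta^{-1}M_\eta$ form a bounded subanalytic family with
  parameters $\eta$ and $t$. The components of the members of such a
  family have uniformly bounded inner diameter \cite{Te}, say at most
  $C$. For small $\eta$ the points of $X$ corresponding to $M_\eta$
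  have norm at least a fixed multiple of $t^q$. Hence each component
  of $M_\eta$ contracts in $M_{(1+KC)\eta}$. The inclusion
  $M_\eta\subset M_{(1+KC)\eta}$ is a homotopy equivalence for
  $t\ll\eta\ll1$, so the lemma follows.
\end{proof}

This gives $(1)\Rightarrow(2)$. In view of (Z3), the next proposition
gives $(2)\Rightarrow(3)$.

\begin{proposition}\label{pr:smooth}
  Let $\cX\subset\C^{n+1}\times\C$ be a degeneration, $t$ being the
  last coordinate.
  \begin{enumerate}
  \item[(i)] If the Milnor fibers at all points of the special fiber
    have no rational homology in positive degrees, then $\cX$ is
    potentially smooth.
  \item[(ii)] If $\cX$ is potentially smooth, then its reduced special
    fiber is smooth.
  \end{enumerate}
\end{proposition}

We make the base change of (Z1) and keep the names $\cX$ and $t$. Each
point $y\in Y$ corresponds to a branch $\cX_y$ of $\cX$ at the image
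of $y$. Let $Z_y$ be the reduced special fiber of this branch.

\begin{lemma}\label{le:tower}
  If $(Y,y)$ is irreducible, then $\mathcal O_{Y,y}$ is a complete
  intersection and is free over $\mathcal O_{Z_y}$.
\end{lemma}
\begin{proof}
  Let $A=\mathcal O_{\cY,y}$ and $D_0=\C\{z_1,\dots,z_n\}$. By
  Weierstrass preparation the local ring of $\cX_y$ is
  $A_1=S_1/(F_1)$, with $S_1=\C\{z,t\}[T_1]$. The ring $A$ is finite
  over $A_1$, and $A[1/t]=A_1[1/t]$.

  Suppose we have Noetherian domains $S_i\subset S_1[1/t]$ and
  $D_{i-1}\supset D_0$ with $S_i/(t)=D_{i-1}[T_i]$, and an element
  $F_i\in S_i$ not divisible by $t$, such that $A_i=S_i/(F_i)$ lies
  between $A_1$ and $A$. Then $A_i/(t)=D_{i-1}[T_i]/(\bar F_i)$ is
  finite over $D_0$. So $\bar F_i$ divides a monic polynomial, and its
  leading coefficient is a unit. The spectrum of $A_i/(t)$ is the
  image of that of $A/(t)$ and is therefore irreducible. Hence
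  $\bar F_i$ is a unit times $P_i^k$, where $P_i$ is monic and
  irreducible over the fraction field of $D_{i-1}$. The coefficients
  of $P_i$ are polynomials over $\mathbb Q$ in those of $P_i^k$, so
  they lie in $D_{i-1}$. Thus
  $$D_i:=D_{i-1}[T_i]/(P_i)$$
  is a domain, finite and free over $D_{i-1}$.

  Suppose $k>1$ and lift $P_i$ to $P\in S_i$. The image of $P$ in the
  reduced ring $A/(t)$ is nilpotent, so $P/t\in A$. On the other hand
  $P/t\notin A_i$, since $P_i\notin(P_i^k)$. As $t,P$ is a regular
  sequence,
  $$S_{i+1}:=S_i[P/t]=S_i[T_{i+1}]/(P-tT_{i+1}),\qquad
  S_{i+1}/(t)=D_i[T_{i+1}]\,.$$
  Write $F_i=t^jF_{i+1}$ with $F_{i+1}\in S_{i+1}$ not divisible by
  $t$. Since $t$ is prime in $S_{i+1}$, the ring $S_{i+1}/(F_{i+1})$
  has no $t$--torsion. It therefore embeds in $A[1/t]$, with image
  $A_i[P/t]$. This produces the next stage, with
  $A_i\subsetneq A_{i+1}$.

  The $A_1$--module $A$ is Noetherian, so we eventually reach $k=1$.
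  Then $A_i/(t)=D_i$ is reduced. Its map to $A/(t)$ has nilpotent
  kernel and so is injective. Together with $A_i[1/t]=A[1/t]$ this
  gives $A_i=A$. Thus
  $\mathcal O_{Y,y}=D_0[T_1,\dots,T_i]/(P_1,\dots,P_i)$, which is a
  complete intersection and is free over $D_1=\mathcal O_{Z_y}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:smooth}]
  (i) Up to homotopy the Milnor fibers of $\cY$ are unions of
  components of those of $\cX$, so they have no rational homology in
  positive degrees. Suppose the singular locus of $Y$ is non-empty, of
  codimension $c\ge1$. Take a general point of a component of
  codimension $c$, and a general normal slice to that component. The
  slice of $\cY$ is a smoothing of the slice of $Y$, which is a
  reduced, non-smooth, isolated singularity of dimension $c$. By the
  Thom--Mather isotopy lemmas, slicing does not change the homotopy
  type of the Milnor fiber.

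  If $c=1$, this Milnor fiber has first Betti number $2\delta-r+1>0$
  by Buchweitz and Greuel \cite{BG}, where $\delta$ and $r$ are the
  delta invariant and the number of branches of the curve. So
  $c\ge2$. Now each germ $(\cY,y)$ is irreducible of dimension $n+1$.
  By Grothendieck's connectedness theorem \cite[XIII 2.1]{SGA2}, its
  hypersurface section $(Y,y)$ cannot be disconnected by removing an
  analytic subset of dimension less than $n-1$. So $(Y,y)$ is
  irreducible, and hence a complete intersection by Lemma
  \ref{le:tower}. But the Milnor fiber of a non-smooth isolated
  complete intersection singularity of dimension $c$ is a bouquet of a
  positive number of $c$--spheres \cite{Lo}. This contradiction shows
  that $Y$ is smooth.

  (ii) By Lemma \ref{le:tower} and flat descent of regularity, each
  $Z_y$ is smooth. Two branches of the hypersurface $\cX$ meet in
  dimension $n$, and they meet only over $t=0$. So all branches have
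  the same reduced special fiber.
\end{proof}

\section{Families of charts}\label{sec:charts}

In this section and the next, $X$ has any codimension and \emph{all
  its zooms are assumed potentially smooth}. We show here that limits
of rescaled coordinate charts of $X$ have weighted homogeneous leading
terms, and that these become simpler under further rescaling.

A \emph{family of charts} consists of an open set $U\subset\C^n$, a
reduced analytic germ $(S,\lambda_0)$, and holomorphic maps
$$p\colon S\to\C^N,\qquad r\colon S\to\C,\qquad
\phi\colon U\times S\to\C^N\,.$$
We require that $p$ and $r$ vanish at $\lambda_0$, that
$r\not\equiv0$, and that $\phi_{\lambda_0}=\phi(\cdot,\lambda_0)$ has
discrete fibers. For $r(\lambda)\ne0$ we require that
$$\iota_\lambda:=p(\lambda)+r(\lambda)\phi_\lambda$$
is an open embedding of $U$ in $X^*$, and that
$|\iota_\lambda|\ge c|r(\lambda)|$ with a fixed $c>0$.

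A map germ $\phi$ at $x\in\C^n$ has \emph{type}
$a=(a_1\le\dots\le a_n)$ if there are coordinates centered at $x$ such
that, for the weights $1/a_i$, the germ $\phi-\phi(x)$ is the sum of a
map of weight $1$ vanishing only at $0$ and of terms of higher weight.
Restricting to the axes shows that the $a_i$ are integers.

\begin{lemma}\label{le:type}
  In a family of charts, $\phi_{\lambda_0}$ has a type at every point
  of $U$.
\end{lemma}
\begin{proof}
  Let the point be $0$. Choose a curve $\lambda(t)$ through
  $\lambda_0$ with $r(\lambda(t))=t^q$. Then
  $\gamma(t)=\iota_{\lambda(t)}(0)$ is an arc of order at most $q$.
  Write
  $$\phi_{\lambda(t)}(u)-\phi_{\lambda(t)}(0)=\varphi(u)+th(u,t)\,.$$
  Let $\cW$ be the closure of $\{(u,v,s):s\ne0,\ \varphi(u)=s^ev\}$,
  with $e$ as in (Z1). The map
  $(u,v,s)\mapsto(v+sh(u,s^{e+1}),s)$ sends $\cW$ to the zoom with arc
  $\gamma(s^{e+1})$ and exponent $q(e+1)+e$. It is finite at the
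  origin and injective for $s\ne0$. By (Z2), the special fiber of the
  normalization of $\cW$ is smooth above the origin.

  Let $A=\C\{u\}$ and let $I$ be the ideal generated by the components
  of $\varphi$. The normalization of $\cW$ is given by the integral
  closure $\bigoplus_{j\in\Z}I_js^{-j}$ of $A[s,Is^{-e}]$, where the
  $I_j$ are ideals of $A$. Its special fiber has the reduced graded
  ring $G=\bigoplus_{j\ge0}I_j/I_{j+1}$. In particular $I_1=\m$. Being
  regular at its vertex, $G$ is a polynomial ring on $n$ homogeneous
  elements, of degrees $d_i>0$ say. Lift them to $u_i\in I_{d_i}$.
  Since $I_j\subset\m^2$ for large $j$, the $u_i$ generate $\m$, so
  they are coordinates. If $u_i$ is given weight $d_i/e$, then $I_j$
  consists of the series of weight at least $j/e$. Finally
  $I\subset I_e$, and $G$ is finite over the subring generated by the
  classes in $I_e/I_{e+1}$ of the components of $\varphi$. So these
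  classes vanish simultaneously only at $0$.
\end{proof}

We next put the family in a normal form. Suppose $\phi_{\lambda_0}$
has type $a$ at $0$, and that exactly $k<n$ of the $a_i$ equal $1$.
Denote the $k$ coordinates of weight $1$ by $z$, and the other
$l=n-k$, of weights $w_i\le\frac12$, by $u$. By changing $p$ we may
assume $\phi_{\lambda_0}(0)=0$. The leading part of $\phi_{\lambda_0}$
is an injective linear map of $z$ plus a function of $u$. So, after a
linear change of coordinates in $\C^N$, we can take the first $k$
components of $\phi_\lambda$ as new coordinates $z$. Then
$$\phi_\lambda(z,u)=(z,\psi(z,u,\lambda)),\qquad
\psi=\sum_\alpha c_\alpha(z,\lambda)u^\alpha\,.$$
Here $\psi(0,u,\lambda_0)$ has a leading part $\psi_0(u)$ of weight
$1$ which vanishes only at $0$.

Let $W$ be the space of polynomial maps $\C^l\to\C^{N-k}$ whose
monomials have weights strictly between $0$ and $1$. Let
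$\beta(z,\lambda)$ be the part of $\psi$ that lies in $W$, so
$\beta(0,\lambda_0)=0$. Let $\mathfrak g$ be the space of polynomial
maps $\chi\colon\C^l\to\C^l$ in which each monomial of $\chi_i$ has
weight less than $w_i$. The graded linear map $\mathfrak g\to W$,
$\chi\mapsto d\psi_0\cdot\chi$, is injective, because $\psi_0$ is
generically an immersion. Fix a graded complement $W'$ of its image.

Consider the effect of the substitution $u\mapsto u+\chi(u)$ on the
class of $\beta$ in $W/W'$. The derivative with respect to $\chi$ at
$(\chi,z,\lambda)=(0,0,\lambda_0)$ is $\chi\mapsto d\psi_0\cdot\chi$
plus terms of higher weight, so it is invertible. By the implicit
function theorem, a substitution with $\chi$ holomorphic in
$(z,\lambda)$ and zero at $(0,\lambda_0)$ achieves
$$\beta(z,\lambda)\in W'\quad\text{for all }(z,\lambda)
\text{ near }(0,\lambda_0)\,.$$
We assume this from now on.

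We now rescale. Put $\delta_\rho u=(\rho^{w_i}u_i)$ and
\begin{equation}\label{eq:resc}
  \Theta(z',u')=(z_0+\rho z',\delta_\rho u'),\qquad
  \phi'=\rho^{-1}\bigl(\phi_\lambda\circ\Theta-\phi_\lambda(z_0,0)\bigr)\,.
\end{equation}
Write $\rho=\kappa^M$ with $M=\prod a_i$, and define $\hat\beta\in W'$
by
\begin{equation}\label{eq:hat}
  \rho^{1-w\cdot\alpha}\hat\beta_\alpha=c_\alpha(z_0,\lambda)
  \qquad(0<w\cdot\alpha<1)\,.
\end{equation}
The differences $c_\alpha(z_0+\rho z',\lambda)-c_\alpha(z_0,\lambda)$
are divisible by $\rho$. Hence, for $(z',u')$ in any fixed ball,
$\phi'$ is a holomorphic function of $(z',u')$ and of the parameter
$\lambda'=(\lambda,z_0,\kappa,\hat\beta)$, including at $\kappa=0$. At
$\lambda'=(\lambda_0,0,0,\hat\beta)$ it is the polynomial map
$$\Phi_{\hat\beta}(z',u')=
\bigl(z',\ \Lambda z'+\psi_0(u')+\hat\beta(u')\bigr)\,,$$
where $\Lambda$ is a fixed linear map. These maps are proper,
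uniformly for bounded $\hat\beta$.

Let $\lambda'$ range over the analytic set defined by \eqref{eq:hat},
and put $p'=p+r\phi_\lambda(z_0,0)$ and $r'=r\rho$. Then
$(p',r',\phi')$ is again a family of charts, with base point any
$(\lambda_0,0,0,\hat\beta)$ which is a limit of parameters with
$r'\ne0$.

To compare types, let $N_a(c)$ be the number of monomials of weight at
most $c$ for the weights $1/a_i$. This function determines $a$. We
write $b\prec a$ if $\prod b_i<\prod a_i$, or if the products are
equal, $b\ne a$, and $N_b\ge N_a$ everywhere. Only finitely many types
have a given product, so $\prec$ is a well-founded partial order.

\begin{lemma}\label{le:drop}
  Let $\beta\in W'$ and suppose $\Phi_\beta$ has type $b$ at
  $x=(0,u_0)$. If $(\beta,u_0)\ne(0,0)$ then $b\prec a$.
\end{lemma}
\begin{proof}
  Let $\deg$ be the weighted degree of polynomials in $(z,u)$, and let
  $\nu$ be the weighted order at $x$ in coordinates exhibiting the
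  type $b$. Let $F$ be a generic linear projection of
  $\Phi_\beta-\Phi_\beta(x)$ to $\C^n$. It is proper of degree
  $M=\prod a_i$, and its local degree at $x$ is $\prod b_i$. So
  $\prod b_i\le M$, and we may assume equality. Then
  $F^{-1}(0)=\{x\}$. For a polynomial $P\ne0$, the product of the
  values of $P$ on $F^{-1}(y)$ is a non-zero polynomial in $y$. It is
  $O(|y|^{M\deg P})$ at infinity and $O(|y|^{M\nu(P)})$ at $0$.
  Therefore
  \begin{equation}\label{eq:nu}
    \nu(P)\le\deg P\,.
  \end{equation}
  So the polynomials of degree at most $c$ inject into
  $\mathcal O_x/\{\nu>c\}$, and $N_a(c)\le N_b(c)$.

  It remains to exclude $b=a$. In that case these injections are
  bijections. Taking $c$ just below $w_i$, we find
  $\chi\in\mathfrak g$ with $\nu(u_i+\chi_i)\ge w_i$ for all $i$. The
  components of
  $$(\psi_0+\beta)(u)-(\psi_0+\beta)(u_0)-\psi_0(u+\chi(u))$$
  have $\deg<1$ and $\nu\ge1$, so they vanish by \eqref{eq:nu}.
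  Suppose $\chi\ne0$, and let $\chi'$ be its non-zero graded part of
  highest degree. Comparing terms shows that $d\psi_0\cdot\chi'$ is a
  graded part of $\beta$. It thus lies in $W'$, which is impossible.
  So $\chi=0$. This gives $u_0=0$ and $\beta=0$, contrary to
  hypothesis.
\end{proof}

\section{Constructing the conical structure}\label{sec:flat}

We now prove $(3)\Rightarrow(1)$. The plan is to blur the metric of
$X$ below a variable length scale. When that scale is proportional to
$|x|$ the blurred metric is conical. The work is to show that blurring
does not change the bi-Lipschitz type. We write $\lesssim$ and
$\simeq$ for inequality and equality up to constant factors.

For $x\in X^*$ and $\rho>0$, let $B(x,\rho)$ be the component
containing $x$ of $\{x'\in X^*:|x'-x|<\rho\}$. For a tangent vector
$\zeta$ at $x$ put
$$\|\zeta\|_\rho=\rho\,\sup\{|dg(\zeta)|:
g\text{ is holomorphic on }B(x,\rho),\ |g|<1\}\,,$$
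and put $\|\zeta\|_0=|\zeta|$. Suppose that in some holomorphic
coordinates $B(x,\rho)$ lies between the balls of radii $c$ and $C$
about $x$, and let $|\zeta|'$ be the length of $\zeta$ in these
coordinates. The Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
  \rho|\zeta|'/C\le\|\zeta\|_\rho\le\rho|\zeta|'/c\,.
\end{equation}

A \emph{scale} is a function $\sigma\colon X^*\to[0,\infty)$ which is
$1$--Lipschitz for the inner distance of $X^*$. It defines the norm
$\|\cdot\|_\sigma=\|\cdot\|_{\sigma(x)}$ at each point $x$. Two scales
$\sigma,\sigma'$ are \emph{$K$--equivalent in} $V\subset X^*$ if there
is a locally bi-Lipschitz homeomorphism $h$ of $X^*$, equal to the
identity outside $V$, such that almost everywhere
$$K^{-1}\|\zeta\|_\sigma\le\|dh(\zeta)\|_{\sigma'}\le K\|\zeta\|_\sigma\,.$$
Let $Q\subset V$ be open sets and $\rho>0$. We call $(Q,V,\rho)$
\emph{$K$--flexible} if two scales are $K$--equivalent in $V$ whenever
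they differ only within $Q$ and are at most $\rho$ where they differ.
This property survives shrinking $Q$ or $\rho$ and enlarging $V$.

\begin{lemma}\label{le:patch}
  Let $(Q_i,V_i,\rho_i)$ be a locally finite family of $K$--flexible
  triples, in which each $V_i$ meets at most $J$ of the $V_j$, itself
  included. Put
  $$\mu_i=\min\bigl(\rho_i,\dist(\cdot,X^*-Q_i)\bigr),\qquad
  \mu=\sup_i\mu_i\,.$$
  Then every scale $\sigma$ is $K^J$--equivalent to $\max(\sigma,\mu)$
  in $\bigcup V_i$.
\end{lemma}
\begin{proof}
  Color the indices with $J$ colors so that the $V_i$ of each color
  are disjoint. Let $\sigma_j$ be the maximum of $\sigma$ and the
  $\mu_i$ of the first $j$ colors. If $i$ has color $j$, then
  $\sigma_{j-1}$ is $K$--equivalent in $V_i$ to
  $\max(\sigma_{j-1},\mu_i)$, which equals $\sigma_j$ on $V_i$. These
  homeomorphisms have disjoint supports, so together they give a
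  $K$--equivalence from $\sigma_{j-1}$ to $\sigma_j$.
\end{proof}

\begin{proposition}\label{pr:flex}
  Take a family of charts and a neighborhood $V$ of a point
  $x_0\in U$. There are a neighborhood $Q$ of $x_0$ and constants
  $\epsilon,K>0$ such that
  $(\iota_\lambda Q,\iota_\lambda V,\epsilon|r(\lambda)|)$ is
  $K$--flexible for all $\lambda$ near $\lambda_0$ with
  $r(\lambda)\ne0$.
\end{proposition}
\begin{proof}
  We take $x_0=0$, identify $U$ with $\iota_\lambda U$, and divide all
  lengths in $X$ by $|r(\lambda)|$. Throughout, $r(\lambda)\ne0$ and
  constants are independent of $\lambda$. We use induction on the type
  $a$ of $\phi_{\lambda_0}$ at $0$, which exists by Lemma
  \ref{le:type}.

  If $a=(1,\dots,1)$ then $\phi_{\lambda_0}$ is an immersion at $0$.
  By \eqref{eq:schwarz} we have $\|\zeta\|_\rho\simeq|\zeta|$ near $0$
  for all small $\rho$, so the identity map will do.

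  Otherwise we use the normal form of Section \ref{sec:charts}. For
  $u\ne0$ let $|u|_*$ be the number $\rho$ with
  $|\delta_{1/\rho}u|=1$, and let $|0|_*=0$. Put
  $$|\beta|_*=\sum_\alpha|\beta_\alpha|^{1/(1-w\cdot\alpha)},\qquad
  R(z,u)=|\beta(z,\lambda)|_*+|u|_*\,.$$
  The first summand of $R$ is uniformly Lipschitz in $z$, since the
  exponents exceed $1$. Moreover $R>0$, because at a zero of $R$ the
  immersion $\phi_\lambda$ would have vanishing $u$--derivative.

  \smallskip\noindent\emph{Step 1: estimates.} Fix $c>0$, and let
  $x=(z_0,u_0)$ and $\rho\ge cR(x)$. In the rescaling \eqref{eq:resc}
  both $\hat\beta$ and $x'=\Theta^{-1}(x)$ are bounded. If
  $(x,\lambda,\rho)$ is close to $(0,\lambda_0,0)$, then $\phi'$ is
  close to the proper map $\Phi_{\hat\beta}$ on a large ball. So
  $\Theta^{-1}B(x,\rho)$ lies between two balls of fixed radii about
  $x'$, and \eqref{eq:schwarz} gives
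  \begin{equation}\label{eq:model}
    \|\cdot\|_\rho\simeq|dz|+\sum_i\rho^{1-w_i}|du_i|
    \quad\text{at }x\,,
  \end{equation}
  with constants depending on $c$. Taking $\rho=R(x)$ and using that
  $\phi'$ has bounded derivative, we also get
  \begin{equation}\label{eq:dist}
    \dist\bigl((z,u),(z,0)\bigr)\lesssim R(z,u)\,.
  \end{equation}

  \smallskip\noindent\emph{Step 2: a covering.} Continue with
  $\rho=R(x)$. Then $x'=(0,u')$ with $|\hat\beta|_*+|u'|_*=1$. As
  $(x,\lambda)\to(0,\lambda_0)$, the pairs $(x',\lambda')$ accumulate
  on a compact set. At each point of that set the rescaled family has
  a type $\prec a$, by Lemmas \ref{le:type} and \ref{le:drop}. So the
  induction hypothesis applies there.

  Let $Q_x^-\subset Q_x\subset V_x$ be the images under $\Theta$ of
  the balls about $x'$ of radii $\eta'/2<\eta'<\eta$. Fix $\eta$ so
  small that $R(x)/2\le R\le2R(x)$ on $V_x$. By induction and
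  compactness we can fix $\eta'$, $\epsilon'$ and $K'$ such that
  $(Q_x,V_x,\epsilon'R(x))$ is $K'$--flexible for all $(x,\lambda)$
  near $(0,\lambda_0)$. We also have
  $$\dist(Q_x^-,X^*-Q_x)\gtrsim R(x)\,.$$
  Indeed, otherwise paths joining the spheres of radii $\eta'/2$ and
  $\eta'$ would accumulate on a non-trivial continuum in a fiber of
  some $\Phi_{\hat\beta}$, whereas these fibers are finite.

  Let $\Omega=\{|z|<\theta,\ |u|_*<\theta\}$. We take $\theta$ so
  small, and $\lambda$ so near $\lambda_0$, that the above holds and
  $V_x\subset V$ for all $x\in\overline\Omega$. Choose points
  $x_i\in\overline\Omega$ successively, each outside the sets
  $Q^-_{x_j}$ of its predecessors, until these sets cover
  $\overline\Omega$. The process stops, since $R$ has a positive
  minimum on $\overline\Omega$. If $V_{x_j}$ meets $V_{x_i}$ then
  $R(x_j)/R(x_i)\in[\frac14,4]$. So in the rescaled coordinates at
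  $x_i$ all such $x_j$ lie in a fixed ball and are a fixed distance
  apart. Their number is thus bounded independently of $\lambda$ and
  $\theta$. Lemma \ref{le:patch} now provides a scale $\mu$ with
  \begin{equation}\label{eq:mu}
    cR\le\mu\le2\epsilon'R\quad\text{on }\Omega\,,
  \end{equation}
  such that every scale $\sigma$ is equivalent in $V$ to
  $\max(\sigma,\mu)$, with a uniform constant. Here $c>0$ does not
  depend on $\theta$, and we use this $c$ in Step 1.

  \smallskip\noindent\emph{Step 3: a radial map.} Let
  $Q=\{|z|<\theta',\ |u|_*<\theta'\}$, where $\theta'$ and $\epsilon$
  are much smaller than $\theta$. Take two distinct scales which
  differ only within $Q$ and are at most $\epsilon$ where they differ.
  Let $\sigma,\sigma'$ be their maxima with $\mu$. By Step 2 it is
  enough to compare $\sigma$ and $\sigma'$. On $\Omega$ they are at
  least $cR$ and at most $\max(\epsilon+\diam\Omega,2\epsilon'R)$. So
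  \eqref{eq:model} applies to them if $\theta$ is small.

  The function $\tau(z)=\sigma(z,0)$ is positive and uniformly
  Lipschitz on $\{|z|<\theta\}$. Put $T=\max(\tau(z),|u|_*)$. On
  $\Omega$ we have $|\sigma-\tau|\lesssim R$ by \eqref{eq:dist}, while
  $R\lesssim\sigma$ and $R\lesssim T$ by \eqref{eq:mu}. Hence
  $\sigma\simeq T$, and
  $$\|\cdot\|_\sigma\simeq|dz|+\sum_iT^{1-w_i}|du_i|
  \quad\text{on }\Omega\,.$$
  Now consider the map
  \begin{equation}\label{eq:H}
    H_\tau(z,u)=(z,y),\qquad y=T\,\delta_{1/T}u\,.
  \end{equation}
  It is a locally bi-Lipschitz homeomorphism of
  $\{|z|<\theta\}\times\C^l$. Its inverse is $u=\delta_T(y/T)$, where
  $T=\max(\tau(z),|y|)$. Almost everywhere
  $$dy_i=T^{1-w_i}du_i+(1-w_i)\frac{y_i}T\,dT,\qquad|y_i|\le T\,.$$
  The first formula for $T$ and the homogeneity of $|u|_*$ give
  $|dT|\lesssim|dz|+\sum T^{1-w_i}|du_i|$. The second formula gives
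  $|dT|\lesssim|dz|+|dy|$. It follows that
  $\|\cdot\|_\sigma\simeq|dz|+|dy|$ on $\Omega$.

  Define $\tau'$ from $\sigma'$ in the same way, and put
  $h=H_{\tau'}^{-1}\circ H_\tau$. This map is the identity for
  $|z|\ge\theta'$, where $\tau=\tau'$, and also for
  $|u|_*\ge\max(\tau,\tau')$. For $|z|<\theta'$ we have
  $$\tau,\tau'\le\max\bigl(\epsilon+\diam Q,\
  2\epsilon'|\beta(z,\lambda)|_*\bigr)<\theta/2\,,$$
  provided $\epsilon$ and $\theta'$ are small and $\lambda$ is near
  $\lambda_0$. So $h$ has compact support in $\Omega$. Extended by the
  identity, it is an equivalence from $\sigma$ to $\sigma'$ with a
  uniform constant.
\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem \ref{th:main}]
  Let $\cY$ be the normalization of the closure of
  $\{(v,s):s\ne0,\ s^ev\in X\}$, with $e$ as in (Z1), and put
  $\pi(v,s)=s^ev$. By (Z3), $\cY$ is smooth and $s$ is a submersion
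  where $v\ne0$. The flow $(v,s)\mapsto(c^ev,s/c)$, $c>0$, lifts to
  $\cY$ and preserves $\pi$. Let $E$ be its generator. Along $s=0$ the
  field $E$ is tangent to the fiber and increases $|v|$. So
  $L=\{s=0,\ |v|=1\}$ is a compact manifold, and for small $s_0$
  Ehresmann's theorem gives
  $$\Sigma:=\{|v|=1,\ 0\le s\le s_0\}\cong L\times[0,s_0]\,.$$
  The map $\pi$ identifies $L\times(0,s_0]$ with a punctured
  neighborhood of $0$ in $X$.

  Local coordinates on the fibers of $\cY$ near points of $L$ are
  families of charts, with $p=0$, $r=s^e$ and $\phi=v$. Fix a
  Hermitian metric on $\cY$ near $L$. For $x=\pi(x')$ with
  $x'\in\Sigma-L$, let $Q^-_x\subset Q_x\subset V_x$ be the images of
  small balls of fixed radii about $x'$ in its fiber. By Proposition
  \ref{pr:flex} and the compactness of $L$, we can choose the radii
  and $\epsilon$ so that the triples $(Q_x,V_x,\epsilon|x|)$ are
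  uniformly flexible near $0$, and so that
  $B(x,2\epsilon|x|)\subset V_x$.

  Repeat the covering argument of Step 2 with $R(x)=|x|$, treating one
  dyadic annulus after another and comparing neighboring fibers by the
  flow of $E$. It shows that the scale $0$ is equivalent to a scale
  $\mu$ with $c|x|\le\mu\le2\epsilon|x|$ near $0$. The homeomorphism
  changes $|x|$ by a bounded factor, so it extends over $0$.

  It remains to compute $\|\cdot\|_\mu$. By \eqref{eq:schwarz},
  $\|d\pi(\zeta)\|_\mu\simeq s^e|\zeta|$ for vectors $\zeta$ at points
  of $\Sigma-L$ which are tangent to the fibers of $s$. The field
  $s\partial_s$ on $L\times[0,s_0]$ has the same image under $d\pi$ as
  $E+s\partial_s$. The latter field is tangent to the fibers, and as
  $s\to0$ it tends to $E$, which is transverse to $L$. With
  $\varrho=s^e$, and with $|d\ell|$ a Riemannian norm on $L$, we
  obtain
  $$\|\cdot\|_\mu\simeq|d\varrho|+\varrho\,|d\ell|\,.$$
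  We thus have a homeomorphism from $(X,0)$ to the cone on $L$ which
  distorts lengths of paths by a bounded factor. It is bi-Lipschitz
  for the inner metrics.
\end{proof}

\section{Conical weighted homogeneous singularities}\label{sec:appl}

In this section we prove Theorems \ref{th:swh}, \ref{th:cone} and
\ref{th:BCI}. We begin with a way of verifying the criterion.

\begin{lemma}\label{le:sep}
  Suppose that for every arc $\gamma$, after a base change, there are
  open embeddings of a neighborhood of $0\in\C^{n-l}\times\C^l$ in
  $X$, for small $t\ne0$, of the form
  $$(z,u)\mapsto\gamma(t)+t^{\ord\gamma}\,
  \Xi_t\bigl(z,\psi_1(z,u_1,t),\dots,\psi_l(z,u_l,t)\bigr)\,.$$
  Here $\Xi_t$ is a holomorphic family of immersions, including at
  $t=0$, with $\Xi_t(0)=0$. The $\psi_i$ are holomorphic and vector
  valued, with $\psi_i(0,0,t)=0$ and $\psi_i(0,u_i,0)\not\equiv0$.
  Then $X$ is metrically conical.
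\end{lemma}
\begin{proof}
  Take a zoom, and a point $y\in Y$ above the origin, in the notation
  of (Z1). After base change there is a section of $\cY$ through $y$.
  By recentering as in (Z3) we may assume it lies over $v=0$.

  Put $q'=q-\ord\gamma$, write
  $\psi_i(0,u_i,t)=\sum_{j\ge1}c_{ij}(t)u_i^j$, and let
  $$m_i=\max_j\,(q'-\ord c_{ij})/j\,.$$
  Some $c_{ij}$ has order $0$, so this maximum exists and is
  non-negative. After base change it is an integer. Substitute
  $t^{q'}z$ for $z$ and $t^{m_i}u_i$ for $u_i$. Then $t^{-q'}\psi_i$
  is holomorphic, and it is non-constant in $u_i$ for $z=t=0$. So the
  embedding takes the form $\gamma(t)+t^q\phi(z,u,t)$, with $\phi$
  holomorphic and $\phi(\cdot,\cdot,0)$ finite. Hence $(\phi,t)$ is
  the normalization of the branch of the zoom that contains $v=0$, and
  $Y$ is smooth at $y$. Now apply Theorem \ref{th:main}.
\end{proof}

For the opposite direction we use coordinates
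$(x,y)\in\C\times\C^n$. Fractional powers of $t$ are understood to be
removed by base change.

\begin{lemma}\label{le:init}
  Let $\{f=0\}$ be a metrically conical isolated singularity of
  multiplicity $m$, and suppose $x^m$ occurs in $f$. Let $\omega\ge1$
  be a rational number with $j\omega+|\alpha|\ge m\omega$ for all
  monomials $x^jy^\alpha$ of $f$. Let $f^\omega$ be the sum of the
  terms where equality holds. Then $f^\omega=G^k$, where $G$ is
  irreducible and $\{G=0\}$ is smooth away from $0$.
\end{lemma}
\begin{proof}
  Let $\cW$ be given by $t^{-m\omega}f(t^\omega\xi,t\eta)=0$. At a
  non-zero point of its special fiber $\{f^\omega=0\}$ we have
  $\eta\ne0$. The map
  $(\xi,\eta,t)\mapsto(t^{\omega-1}\xi,\eta,t)$ is finite on $\cW$
  there, and injective for $t\ne0$. By Theorem \ref{th:main}, (Z3) and
  (Z2), $\cW$ is potentially smooth at this point. So the reduced
  hypersurface $\{f^\omega=0\}$ is smooth away from $0$, by
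  Proposition \ref{pr:smooth}(ii). It is irreducible, since two
  components would meet in dimension $n-1\ge1$.
\end{proof}

Taking $\omega=1$ and generic linear coordinates, we see that the
lowest degree form $f_m$ of a conical hypersurface is a power $g^k$ of
a smooth form $g$. This is the first assertion of Theorem
\ref{th:cone}.

\begin{proof}[Proof of Theorem \ref{th:swh}]
  Since $f_0$ has an isolated singularity, it contains for each $i$ a
  monomial $x_i^ax_j$. We write $x=x_0$ and $y=(x_1,\dots,x_n)$.

  Suppose $w_0=1/m$ and $w_1=\dots=w_n$. If $w_0>w_1$, the only
  monomial $x_0^ax_j$ of weight $1$ is $x^m$, so it occurs in $f_0$.
  If $w_0=w_1$ we arrange this by a linear change. Put
  $\omega=w_0/w_1$. Along an arc $\gamma$ we then have
  $\ord x\ge\omega d$, where $d=\ord y=\ord\gamma$. Substitute
  $x=t^{\omega d}\xi$ and $y=t^d\eta$. This turns $X$ into a
  deformation of $\{f_0=0\}$, and $\gamma$ into a section through a
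  smooth point of $\{f_0=0\}$. The map
  $t^{-d}(x,y)=(t^{(\omega-1)d}\xi,\eta)$ is finite on $\{f_0=0\}$ at
  $t=0$, and has rank at least $n-1$ there. So in suitable coordinates
  centered on the section it has the form of Lemma \ref{le:sep} with
  $l=1$. Thus $X$ is conical.

  Conversely, let $X$ be conical of multiplicity $m$. The weights are
  invariants of $X$, since they can be read off from its spectrum,
  whose generating function is $\prod(T^{w_i}-T)/(1-T^{w_i})$
  \cite{AGV}. So we are done if Lemma \ref{le:init} holds with $k=1$
  in any coordinates, and we may assume that $k\ge2$ each time we use
  it. We need the following remark. If a form of degree $d$ is a
  $k$--th power, $k\ge2$, and contains $x_i^{d-1}x_j$, then it
  contains $x_i^d$. For otherwise it would vanish on the $x_i$--axis
  while its differential did not.

  Let $x_0^ax_j$ occur in $f_0$. Then $a+1\ge m$ and $aw_0<1\le mw_0$,
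  so $a=m-1$. The part of $f_m=g^k$ of weight $1$ is a $k$--th power
  containing this monomial. By the remark it contains $x_0^m$, so
  $w_0=1/m$. Thus $g$ involves only variables of weight $w_0$. If all
  weights are equal there is nothing more to prove. Otherwise the
  smooth form $g$ omits a variable, so it is linear, and we may assume
  $f_m=x^m$.

  Weierstrass preparation and a Tschirnhaus substitution now give
  $$f=x^m+h_2(y)x^{m-2}+\dots+h_m(y)\,.$$
  Both operations preserve semi-weighted homogeneity with the given
  weights. Apply Lemma \ref{le:init} with
  $\omega=\min_j(\ord h_j)/j>1$. Since $f^\omega=G^k$ is not $x^m$ and
  has no term in $x^{m-1}$, the polynomial $G$ has degree at least $2$
  in $x$, and so $G\in\m^2$. As $G$ is irreducible, $G(0,y)\ne0$.
  Hence $b:=m\omega=\ord h_m$ is an integer, and $bw_1\ge1$.

  Suppose $bw_1>1$, and let $x_1^ax_j$ occur in $f_0$. If $j=0$ then
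  $a\ge(m-1)b/m$, and the monomial would have weight greater than $1$.
  So $j\ne0$. Then $a+1\ge b$ and $aw_1<1<bw_1$, so $a=b-1$. By the
  remark, the part of $G(0,y)^k$ of weight $1$ contains $x_1^b$. This
  is a contradiction.

  So $bw_1=1$. Then $f^\omega$ involves only $x$ and variables of
  weight $w_1$. But $G\in\m^2$ has an isolated singularity, so it
  involves every variable. Hence $w_1=\dots=w_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cone}]
  It remains to show that a conical Newton non-degenerate $f$ has the
  stated form. By non-degeneracy, a repeated factor of the polynomial
  of a compact face has no zero in the torus, so it is a monomial. Let
  $f_m=g^k$. If $k=1$, then $f$ is semi-weighted homogeneous with
  equal weights. Otherwise $g$ is a multiple of a coordinate $x$.
  Apply Lemma \ref{le:init} with the largest admissible $\omega$. Then
  $f^\omega$ is a face polynomial which is not a monomial, so
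  $f^\omega=G$ has an isolated singularity. The weights are $1/m$ for
  $x$ and $1/(m\omega)$ for all other variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:BCI}]
  Let $b$ be the largest exponent. Suppose first that $n$ variables
  $y$ have exponent $b$. Then the equations can be written
  $x_j^{a_j}=h_j(y)$, with forms $h_j$ of degree $b$. Given an arc of
  order $d$, substitute
  \begin{equation}\label{eq:sub}
    y=t^d\eta,\qquad x_j=t^{db/a_j}\xi_j\,.
  \end{equation}
  The arc then ends at a smooth point $(\xi^0,\eta^0)$ of $X$. Let $J$
  be the set of $j$ with $\xi^0_j=0$. By smoothness, the $h_j$ with
  $j\in J$ can be completed by functions $z$ to coordinates at
  $\eta^0$. Then $z$ and the $\xi_j$, $j\in J$, are coordinates on
  $X$. The map $t^{-d}(x,y)$ is obtained by applying a family of
  immersions to $z$ and the pairs
  $(\xi_j^{a_j},t^{d(b/a_j-1)}\xi_j)$, $j\in J$. After centering on
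  the arc, Lemma \ref{le:sep} applies.

  Now suppose only $r<n$ variables $y$ have exponent $b$. A general
  fiber $F=X\cap\{y=\eta^0\}$ is the Milnor fiber of the weighted
  homogeneous isolated complete intersection singularity
  $X\cap\{y=0\}$. So $F$ contains a rationally non-trivial cycle of
  dimension $n-r>0$. The map $y\colon X\to\C^r$ is a trivial fibration
  over a ball $D$ about $\eta^0$, so the cycle remains non-trivial in
  $X\cap\{y\in D\}$. Let $\gamma$ be the $\C^*$--orbit of a point of
  $F$, and let $q=d=\ord\gamma$. For small $t$, \eqref{eq:sub}
  identifies the Milnor fiber of this zoom with a subset of
  $X\cap\{y\in D\}$ containing the cycle. By Lemma \ref{le:contr}, $X$
  is not conical.
\end{proof}

We end with an example showing that the zooms with $q>\ord\gamma$
cannot be left out of Theorem \ref{th:main}. Let $h_6,h_{10},h_{14}$
be general forms of the indicated degrees in $y\in\C^3$, and consider
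the threefold
$$(x^3-h_6)^2=x^2h_{10}+h_{14}\,.$$
Putting $y=t\eta$, $x=t^2\xi$ and $x^3-h_6=t^7\zeta$ gives
$$\xi^3-h_6(\eta)=t\zeta,\qquad
\zeta^2=\xi^2h_{10}(\eta)+h_{14}(\eta)\,.$$
The fiber at $t=0$ is smooth away from the origin and finite over
$\eta$--space. So the singularity is isolated, and all zooms with
$q=\ord\gamma$ are potentially smooth.

Now take a non-zero point of that fiber with $\xi=\zeta=0$, and
coordinates $(z,\xi,\zeta)$ there. The components of the centered
limit chart generate the ideal $(z,\xi^3,\zeta^2-\xi^2h_{10})$. This
ideal has multiplicity $6$ and the chart has rank $1$, so the type
could only be $(1,2,3)$. For that type, an element of the ideal with
zero differential has Hessian of rank at most $1$ on the kernel of the
differential of the chart. But $\zeta^2-\xi^2h_{10}$ has rank $2$
there. By Lemma \ref{le:type} and Theorem \ref{th:main}, the threefold
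is not metrically conical.

\end{document}
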